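\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{examp}[thm]{Example}

\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mot}{Mot}
\DeclareMathOperator{\Hall}{Hall}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Cp}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
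\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\can}{\mathrm{can}}

\title{Refined Donaldson--Thomas theory\\ without a choice of orientation data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Motivation of the paper}

The numerical Donaldson--Thomas count of a family of objects in a 3-Calabi--Yau category is an Euler characteristic weighted by Behrend's function \cite{Beh}. No choices enter this definition, so derived equivalences preserve the count. Many calculations proceed by combining this symmetry with wall crossing.

Kontsevich and Soibelman \cite{KS} refined the count by replacing Behrend's function with a motivic vanishing cycle. They obtain an \emph{integration map}, a ring homomorphism from the motivic Hall algebra to a quantum torus, and with it a refined wall crossing formula. The construction needs \emph{orientation data}, a square root of the virtual canonical bundle that is compatible with direct sums. The answer depends on this square root, even after passing to Serre polynomials. So the refinement keeps wall crossing, but it puts the symmetry in doubt. Davison \cite[\S 2.5]{Dav} posed the resulting problem as a question together with a requirement, which we combine as follows.

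\begin{que}\label{mainq}
\textbf{Does a 3-Calabi--Yau category, with no further input, determine a refined integration map that is preserved by all Calabi--Yau equivalences?}
\end{que}

The approach of \cite{Dav} is to build orientation data from a presentation of the category and then compare presentations. This gives invariance under cluster mutations, the conifold flop and a class of tilts. The conclusion drawn there is that a choice remains necessary in general. Since then, Joyce and Upmeier \cite{JU} have used gauge theory to construct orientation data on compact Calabi--Yau threefolds. Their input is the underlying manifold, on which a derived equivalence need not act. The general constructions of the integration map \cite{Bu} and of the cohomological Hall algebra \cite{KPS} take orientation data as a hypothesis.

We show that Question \ref{mainq} has a positive answer for Serre polynomials, and for compact threefolds also for Hodge polynomials. In the statement, $\Gamma$ is the group of components of the stack of objects and $\chi$ is the Euler form. The quantum torus has the product
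\[
x^\gamma x^\delta=\LL^{\chi(\gamma,\delta)/2}x^{\gamma+\delta},
\]
where $\LL^{1/2}$ has Serre polynomial $-t$. Good subcategories are defined in Section \ref{good}. They include the usual categories of semistable objects.

\begin{thm}\label{main}
Let $\CC$ be a 3-Calabi--Yau category of finite type over $\Cp$. For every good subcategory $\Aa\subset\CC$ there is a ring homomorphism
\[
\Phi^{\can}:\Hall(\Aa)\longrightarrow\bigoplus_{\gamma\in\Gamma}\QQ(t)\,x^\gamma ,
\]
depending on no choices, with the following properties.
\begin{enumerate}
\item Its value on a family of objects does not depend on the good subcategory containing the family. It is preserved by every Calabi--Yau equivalence $\CC\simeq\CC'$.
\item Its value on a family of class $\gamma$ parameterised by a variety $Z$ is $x^\gamma$ times a Laurent polynomial. At $t=1$ this polynomial gives the Euler characteristic of $Z$ weighted by the Behrend function of the stack of objects.
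\item Suppose that $\CC$ is an admissible subcategory of $\Perf(X)$ with $X$ smooth and projective, for example $\Perf(X)$ itself for a Calabi--Yau threefold. Then $\Phi^{\can}$ lifts to a homomorphism whose coefficients are Hodge polynomials with monodromy, and the lift again satisfies (1).
\end{enumerate}
\end{thm}

To prove this we attach to $\CC$ a torsion-free abelian group $\Lambda$ with an alternating form. Each quadratic refinement of the form with values in $\QQ/\ZZ$ gives an integration map. The refinements with values in $\frac12\ZZ/\ZZ$ give Kontsevich--Soibelman maps, and in general we have no way to prefer one of these. However, they lie inside a \emph{connected} family, on which the Serre polynomial has a generic value. That value is $\Phi^{\can}$.

When the form is even, zero is a quadratic refinement, and we can keep the whole motive.

\begin{thm}\label{even}
If the form on $\Lambda$ takes only even values, then $\CC$ has distinguished orientation data. These data, and the resulting integration map with coefficients in the ring of motives, are preserved by every Calabi--Yau equivalence.
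\end{thm}

This applies to every quiver with a polynomial potential, and to the very general quintic. When the form is not even, we obtain a canonical map only at the level of Theorem \ref{main}. We do not construct one with values in the full ring of motives.

Three ideas are borrowed. Nekrasov and Okounkov \cite[\S 6]{NO} obtained square roots of the virtual canonical bundle by viewing it as the diagonal of a symmetric line bundle. The link between square roots and quadratic forms is modelled on Johnson's description of spin structures on a surface \cite{Joh}. Twisting by a generic rank one local system comes from generic vanishing theory \cite{GL}, and its compatibility with convolution is exploited in \cite{KW}.

\subsection{Structure of the paper}

Section \ref{role} recalls how orientation data produce an integration map, and ends with an example that suggests how to remove the choice. In Section \ref{loops} we define $\Lambda$ and construct orientation data from quadratic refinements, using only winding numbers. Section \ref{twist} is about Serre and Hodge polynomials with twisted coefficients and does not involve categories. We prove the theorems in Section \ref{proofs}, and Section \ref{examples} contains examples.

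\subsection{Notation and conventions}\label{notation}

We work over $\Cp$. A \emph{3-Calabi--Yau category of finite type} is a dg category $\CC$ of finite type \cite{TV} with a Calabi--Yau structure of dimension 3 \cite{BD}. A Calabi--Yau equivalence is an equivalence preserving this structure. Objects are always pseudo-perfect. We write $\MM$ for the classical truncation of the stack of objects \cite{TV}. Its derived enhancement is $(-1)$-shifted symplectic, and the underlying pairing is Serre duality \cite{BD}.

On $\MM\times\MM$ there is a line bundle
\[
L(E,F)=\det\RHom(E,F).
\]
Its restriction to the diagonal is the virtual canonical bundle $K$. Serre duality $\RHom(F,E)\simeq\RHom(E,F)^\vee[-3]$ gives an isomorphism $\sigma:L(E,F)\to L(F,E)$. We use two standard properties.
\begin{itemize}
\item[(L1)] $L$ is multiplicative on exact triangles in each variable.
\item[(L2)] Up to locally constant signs, $\sigma^2$ is the identity and $\sigma$ respects the decomposition of $L$ given by a direct sum in either variable.
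\end{itemize}
The signs will play no role, and all our line bundles are ungraded.

Let $M$ be the topological realization of $\MM$ \cite{Bl}. This is the homotopy colimit of the spaces $Y(\Cp)$ over affine schemes $Y\to\MM$ of finite type. Realization preserves finite products, so $L$, $\sigma$ and the direct sum have topological counterparts, for which (L1) and (L2) hold up to homotopy. We put $\Gamma=\pi_0(M)$. The homology of a stack is that of its realization, with coefficients in $\ZZ$ unless others are shown.

\section{Integration maps and the role of orientation data}\label{role}

\subsection{Motives and orientation data}

Let $\fY$ be an algebraic stack with affine stabilizers. We use the monodromic motives over $\fY$ of \cite{BJM,BBBJ,Bu}, with $\LL$ and all $\LL^n-1$ inverted. Write $\Mot(\fY)$ for those supported on substacks of finite type. They are generated by classes $[Z]$, where $Z$ is a variety with a good action of some $\mu_n$ and a map $[Z/\mu_n]\to\fY$. The relations are cutting and pasting, together with the relation that identifies a linear action on an affine space factor with the trivial action. The product is the convolution product, which we recall in Section \ref{twist}.

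We take $\LL^{1/2}=1-[\mu_2]$. For a $\mu_2$-torsor $P$ on $\fY$ we set $\Upsilon(P)=\LL^{-1/2}(1-[P])$. As in \cite{BJM}, we impose $\Upsilon(P\otimes P')=\Upsilon(P)\Upsilon(P')$.

An \emph{orientation} is an isomorphism class of square roots $K^{1/2}$ of $K$ on $\MM$. By (L1) and $\sigma$ we have $K_{E\oplus F}\cong K_E\otimes K_F\otimes L(E,F)^2$.

\begin{defn}
An orientation is \emph{orientation data} if
\begin{equation}\label{od}
K^{1/2}_{E\oplus F}\cong K^{1/2}_E\otimes K^{1/2}_F\otimes L(E,F)
\end{equation}
as square roots on $\MM\times\MM$.
\end{defn}

\subsection{The integral identity}\label{good}

Call a full subcategory $\Aa\subset\CC$ \emph{good} if it contains $0$, it is closed under extensions, and its objects form an open substack $\fM\subset\MM$ with the following property: $\fM$ is an algebraic stack with affine diagonal, and is Nisnevich locally of the form $[\Spec B/\mathrm{GL}_n]$. Finite-dimensional modules over a Jacobi algebra are an example. So are the semistable objects of a fixed phase or reduced Hilbert polynomial, when their stack has affine diagonal and a good moduli space \cite{AHR}.

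Let $\fM^{(2)}$ be the stack of exact triangles $E_1\to E_2\to E_3$ in $\Aa$, with projections $p_i$ to $\fM$. The algebra $\Hall(\Aa)$ is spanned by finite type stacks with affine stabilizers over $\fM$, modulo the usual motivic relations. Its product is
\[
f\star g=p_{2!}(p_1,p_3)^*(f\boxtimes g).
\]

An orientation $o$ determines a monodromic motive $\nu_o$ over $\fM$, the motivic Behrend function \cite{BJM,BBBJ,Bu}. On a critical chart $(U,W)$ it is the normalized motivic vanishing cycle of $W$, multiplied by $\Upsilon$ of the torsor that compares $o$ with $K_U$. Hence twisting $o$ by a $\mu_2$-torsor $P$ has the effect
\begin{equation}\label{change}
\nu_{o\otimes P}=\nu_o\cdot\Upsilon(P).
\end{equation}
The pullback of $\nu_o$ to a variety is a $\ZZ[\LL^{-1}]$-linear combination of classes of varieties, and its fibrewise Euler characteristic is the Behrend function of $\fM$.

We need one substantial theorem about $\nu_o$. It is the global form of the integral identity of \cite{KS,Le}.

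\begin{thm}[Bu {\cite[Theorem 4.2.2]{Bu}}]\label{ii}
Let $\Aa$ be good and let $o$ be orientation data. Then over $\fM_\gamma\times\fM_\delta$ we have
\[
(p_1,p_3)_!\,p_2^*\nu_o=\LL^{\chi(\gamma,\delta)/2}\,\nu_o\boxtimes\nu_o .
\]
\end{thm}

This is the case of two-step filtrations in Bu's theorem. Equation (\ref{od}) says that the orientation induced on the substack $\fM\times\fM$ of graded points is the product orientation. It follows that
\begin{equation}\label{ksmap}
f\longmapsto\sum_\gamma\Big(\int_{\fM_\gamma}f\cdot\nu_o\Big)x^\gamma
\end{equation}
is a ring homomorphism. This is the Kontsevich--Soibelman integration map. We use the local hypothesis on $\fM$ only to have $\nu_o$ and Theorem \ref{ii} available.

\subsection{A basic example}

Suppose that a moduli space of stable objects is a smooth projective curve $C$ of genus $g\geq1$. Its virtual canonical bundle is $K_C^2$, and the square roots are the bundles $K_C\otimes P$ with $P\in H^1(C,\mu_2)$. Up to a normalizing factor, the refined invariant is the cohomology of $C$ with coefficients in $P$. Its Serre polynomial is
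\[
1-2gt+t^2\quad\text{if $P$ is trivial},\qquad (2-2g)t\quad\text{otherwise}.
\]
So the choice matters. Now tensor $P$ with a general unitary local system of rank one. The answer becomes $(2-2g)t$ for every $P$, and the Euler characteristic is unchanged.

To do this for a whole category we need a connected family of local systems on $\MM$. They must be multiplicative on exact triangles, so that the Hall product survives. The family must also absorb the differences between orientation data in some class that equivalences preserve. The next section provides both the family and the class.

\section{Orientation data from loops}\label{loops}

\subsection{A pairing on loops}

For $\xi,\eta\in H_1(M)$, let $\langle\xi,\eta\rangle\in\ZZ$ be the value of $c_1(L)$ on $\xi\times\eta$. The isomorphism $\sigma$ shows that $c_1(L)$ is invariant under exchange of the two factors. The exchange sends $\xi\times\eta$ to $-\eta\times\xi$, so the pairing is alternating.

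\begin{defn}
Let $\Lambda$ be the quotient of $H_1(M)$ by the radical of $\langle\,,\rangle$, and let $h:H_1(M)\to\Lambda$ be the projection. A \emph{refinement} is a function $q:\Lambda\to\QQ/\ZZ$ satisfying
\[
q(\lambda+\mu)=q(\lambda)+q(\mu)+\tfrac12\langle\lambda,\mu\rangle .
\]
We call $q$ \emph{real} if its values lie in $\frac12\ZZ/\ZZ$.
\end{defn}

The group $\Lambda$ is torsion-free. Real refinements exist: choose an ordered basis $(e_i)$ of $\Lambda/2\Lambda$, and set $q(\sum x_ie_i)=\frac12\sum_{i<j}x_ix_j\langle e_i,e_j\rangle$. The refinements form a torsor under $\Hom(\Lambda,\QQ/\ZZ)$.

By (L1), the class in $\Lambda$ of a loop is additive on exact triangles. In particular, on $H_1(\fM^{(2)})$ we have
\begin{equation}\label{additive}
h\circ p_{2*}=h\circ p_{1*}+h\circ p_{3*}.
\end{equation}

\subsection{The construction of orientation data}

Let $K^\times\to M$ be the complement of the zero section in $K$. We first assign a parity to each loop in $K^\times$.

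Let $\tilde\xi$ be a loop based at $k\in K_x^\times$, lying over a loop $\xi$ in $M$. Consider the line bundle with fibre $L(\xi(r),\xi(s))$ on the triangle
\[
T=\{(r,s):0\leq s\leq r\leq1\}.
\]
Its fibre at each vertex is $K_x$. Choose a nowhere zero section $a(r)\in L(\xi(r),x)$ with $a(0)=a(1)=k$. Let $a^\dagger(s)\in L(x,\xi(s))$ be the constant multiple of $\sigma(a(s))$ with $a^\dagger(0)=a^\dagger(1)=k$.

Place $a$ on the side $s=0$, $a^\dagger$ on the side $r=1$, and $\tilde\xi$ on the side $r=s$. This gives a nowhere zero section over $\partial T$. Define $n(\tilde\xi)\in\ZZ/2$ to be the parity of its winding number, measured in any trivialization over $T$.

\begin{lem}\label{parity}
The parity $n(\tilde\xi)$ depends only on the free homotopy class of $\tilde\xi$. It is $1$ on a loop that goes once round a fibre of $K^\times$. For loops with a common base point,
\[
n(\tilde\xi\tilde\eta)=n(\tilde\xi)+n(\tilde\eta)+\langle\xi,\eta\rangle\pmod 2 .
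\]
\end{lem}

\begin{proof}
Another choice of $a$ differs from the first by a loop in $\Cp^\times$, of degree $m$ say. Then $a^\dagger$ changes by the same loop. The oriented boundary of $T$ runs along both of these sides in the direction of increasing parameter, so the winding number changes by $2m$.

Along a homotopy of $\tilde\xi$ we can choose $a$ continuously, which proves homotopy invariance. For a loop round a fibre we can take $a$ constant, and the winding number is $\pm1$.

For a product, use the concatenation of $a_\xi$ and $a_\eta$. The lines $r=\frac12$ and $s=\frac12$ cut $T$ into the triangle of $\xi$, the triangle of $\eta$, and the square $s\leq\frac12\leq r$. Place $a_\xi^\dagger$ on the vertical cut and $a_\eta$ on the horizontal cut. The two triangles contribute $n(\tilde\xi)$ and $n(\tilde\eta)$. The square carries $a_\eta$ on both horizontal sides and $a_\xi^\dagger$ on both vertical sides. Its contribution is therefore, up to sign, the degree of $L$ on the torus $\eta\times\xi$.
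\end{proof}

Isomorphism classes of topological square roots of $K$ correspond to double covers of $K^\times$ that are nontrivial on each fibre. They also correspond to isomorphism classes of algebraic square roots. Indeed, square roots are the sections of a $\mu_2$-gerbe. On a scheme of finite type, the algebraic and topological groupoids of sections agree, by comparison of \'etale and singular cohomology in degrees at most two. We then take the limit over schemes mapping to $\MM$.

Let $q$ be a real refinement. By Lemma \ref{parity}, the formula
\begin{equation}\label{oq}
o_q(\tilde\xi)=q(h(\xi))+\tfrac12n(\tilde\xi)
\end{equation}
is additive in $\tilde\xi$ and nonzero on the fibres. So it defines a class $o_q\in H^1(K^\times,\frac12\ZZ/\ZZ)$, and hence an orientation.

\begin{prop}\label{exists}
For every real refinement $q$, the orientation $o_q$ is orientation data. If $q'$ is another real refinement, then $o_{q'}$ is the twist of $o_q$ by the $\mu_2$-torsor with monodromy $(q'-q)\circ h$.
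\end{prop}

\begin{proof}
The second statement is immediate from (\ref{oq}).

For the first, let $N\to M\times M$ be the bundle of triples $(k_E,k_F,\ell)$ of nonzero elements of $K_E$, $K_F$ and $L(E,F)$. It has three maps to $K^\times$: the projections $\pi_1$ and $\pi_2$, and
\[
m(k_E,k_F,\ell)=k_E\otimes\ell\otimes\sigma(\ell)\otimes k_F\in K_{E\oplus F}.
\]
The class $m^*o_q-\pi_1^*o_q-\pi_2^*o_q$ is the pullback of the torsor of isomorphisms between the two sides of (\ref{od}). The fibres of $N$ are connected, so it suffices to show that this class vanishes. The group $H_1(N)$ is generated by loops on which $(F,k_F)$ is constant and loops on which $(E,k_E)$ is constant.

Take a loop of the first kind, with $E=\xi(r)$, $k_E=\tilde\xi(r)$ and $\ell=\ell(r)$. Let $\tilde\zeta$ be its image under $m$, which lies over $\zeta=\xi\oplus F$. By (L1), $h(\zeta)=h(\xi)$. On $T$ we have
\[
L(\zeta(r),\zeta(s))=L(\xi(r),\xi(s))\otimes\big[L(\xi(r),F)\otimes L(F,\xi(s))\otimes K_F\big].
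\]
The bracketed factor has the nowhere zero section
\[
\rho(r,s)=\ell(r)\otimes\sigma(\ell(s))\otimes k_F
\]
over all of $T$. Compute $n(\tilde\zeta)$ using $a_\zeta(r)=a_\xi(r)\otimes\rho(r,0)$. By (L2), $a_\zeta^\dagger(s)=a_\xi^\dagger(s)\otimes\rho(1,s)$. Also $\tilde\zeta(r)=\tilde\xi(r)\otimes\rho(r,r)$. So the boundary section for $\tilde\zeta$ is the boundary section for $\tilde\xi$ tensored with $\rho$. Hence $n(\tilde\zeta)=n(\tilde\xi)$, and $o_q(\tilde\zeta)=o_q(\tilde\xi)$ as required.

For a loop of the second kind, the same argument applies with $\rho(r,s)=k_E\otimes\ell(s)\otimes\sigma(\ell(r))$.
\end{proof}

\subsection{The set of choices}

We have used only $\MM$, $L$ and $\sigma$. A Calabi--Yau equivalence $\Psi:\CC\to\CC'$ preserves these. It therefore induces an isometry $\Psi_*:\Lambda_{\CC}\to\Lambda_{\CC'}$, and
\begin{equation}\label{natural}
\Psi^*o_q=o_{q\circ\Psi_*}.
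\end{equation}
So equivalences permute the orientation data $o_q$ among themselves.

\begin{rem}\label{noq}
If the form has rank at least four modulo $2$, it does not single out a real refinement. Suppose that $q$ is invariant under all transvections $\lambda\mapsto\lambda+\langle\lambda,\mu\rangle\mu$. Then $q(\mu)=\frac12$ for every $\mu$ outside the radical modulo $2$. This is impossible on an isotropic plane meeting that radical trivially, since $q$ is linear on such a plane.
\end{rem}

\section{Twisted realizations}\label{twist}

\subsection{Hodge polynomials with coefficients}

Let $R$ be the ring of Laurent polynomials in rational powers of $u$ and $v$, with all $(uv)^n-1$ inverted. Put $e_0=1$, and $e_\alpha=u^\alpha v^{1-\alpha}$ for rational $0<\alpha<1$.

Let $\VV$ be a rank one local system on $\fY$ whose monodromies are roots of unity, and let $[Z]$ be a generator of $\Mot(\fY)$. The group $H_c^i(Z,\VV)$ is a summand of the compactly supported cohomology of a finite cover of $Z$. So it has Hodge numbers $h^{a,b}$ and an action of $\mu_n$. Index the eigenspaces by $\alpha\in[0,1)\cap\QQ$, in the way fixed below, and set
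\[
\mathsf{E}([Z],\VV)=\sum_{i,a,b,\alpha}(-1)^i\,h^{a,b}\big(H^i_c(Z,\VV)_\alpha\big)\,u^av^b\,e_\alpha\in R .
\]
This respects cutting and pasting and the relation for linear actions. Multiplication by $\LL$ becomes multiplication by $uv$. For a map $p$ of stacks, the definition gives
\begin{equation}\label{push}
\mathsf{E}(p_!f,\VV)=\mathsf{E}(f,p^*\VV).
\end{equation}
The \emph{Serre polynomial} $\mathsf{S}(f,\VV)\in\QQ(t)$ is obtained by setting $u=v=t$. Note that $\LL^{1/2}$ is sent to $-e_{1/2}$, and so to $-t$.

\begin{lem}\label{mult}
We have
\[
\mathsf{E}(f\boxtimes g,\VV\boxtimes\VV')=\mathsf{E}(f,\VV)\,\mathsf{E}(g,\VV'),\qquad
\mathsf{E}(f\cdot\Upsilon(P),\VV)=\mathsf{E}(f,\VV\otimes\VV_P),
\]
where $\VV_P$ is the sign local system of $P$. In particular, $\mathsf{E}$ respects the relation imposed on $\Upsilon$.
\end{lem}

\begin{proof}
The convolution product of $[Z]$ and $[Z']$ is computed from their product or fibre product $W$, with its action of $\mu_n^2$, as
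\[
[W\times^{\mu_n^2}J_0]-[W\times^{\mu_n^2}J_1],\qquad J_c=\{x^n+y^n=c\}\subset\mathbb{G}_m^2 .
\]
The local system is pulled back from the base. So the K\"unneth formula reduces us to the cohomology of Fermat curves, exactly as for constant coefficients \cite{DL}. The $(\alpha,\beta)$-eigenspace of $H_c^*(W,\VV)$ contributes to the eigenspace $\alpha+\beta$ modulo $1$, and its Hodge polynomial is multiplied by
\[
\begin{cases}
1&\text{if }\alpha\beta=0,\\
v&\text{if }\alpha\beta\neq0\text{ and }\alpha+\beta<1,\\
uv&\text{if }\alpha+\beta=1,\\
u&\text{if }\alpha+\beta>1.
\end{cases}
\]
The two complex conjugate ways of indexing eigenspaces exchange $u$ and $v$ here. We use the one that gives this list. In each case the factor is $e_\alpha e_\beta/e_{\alpha+\beta}$. Thus the $(\alpha,\beta)$-eigenspace enters $\mathsf{E}$ with weight $e_\alpha e_\beta$. This proves the first formula.

For the second, take $W=Z\times_{\fY}P$. The invariant and anti-invariant parts of its cohomology under $\mu_2$ are $H_c^*(Z,\VV)$ and $H_c^*(Z,\VV\otimes\VV_P)$. Hence
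\[
\mathsf{E}([Z]\cdot(1-[P]),\VV)=-e_{1/2}\,\mathsf{E}([Z],\VV\otimes\VV_P).
\]
Dividing by the image $-e_{1/2}$ of $\LL^{1/2}$ gives the result.
\end{proof}

\subsection{Generic values}

In this subsection $\Lambda$ is any torsion-free abelian group.

\begin{defn}
A function $\varphi$ on $\Hom(\Lambda,\QQ/\ZZ)$ has \emph{generic value} $c$ if there are a finitely generated subgroup $\Lambda'\subset\Lambda$ and a dense open subset $O$ of the torus $\Hom(\Lambda',\RR/\ZZ)$ such that $\varphi(\psi)=c$ whenever $\psi|_{\Lambda'}\in O$.
\end{defn}

\begin{lem}\label{formal}
Generic values are unique, and they are compatible with sums and products. They are unchanged by isomorphisms of $\Lambda$ and by translations of $\Hom(\Lambda,\QQ/\ZZ)$.
\end{lem}

\begin{proof}
We may always enlarge $\Lambda'$, because restriction of characters is a surjective open map of tori. Every torsion character of $\Lambda'$ extends to $\Lambda$, since $\QQ/\ZZ$ is divisible. The claims now follow from two facts: dense open sets are preserved by finite intersections and by homeomorphisms, and each of them contains a torsion point.
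\end{proof}

Suppose we are given a homomorphism $h:H_1(\fY)\to\Lambda$. For $\psi\in\Hom(\Lambda,\QQ/\ZZ)$, let $\VV_\psi$ be the local system with monodromy $\exp(2\pi i\,\psi\circ h)$. Call $h$ \emph{unramified} if it kills the loop around every puncture of every smooth curve mapping to $\fY$.

\begin{prop}\label{generic}
For every $f\in\Mot(\fY)$, the function $\psi\mapsto\mathsf{S}(f,\VV_\psi)$ has a generic value. If $h$ is unramified, then $\psi\mapsto\mathsf{E}(f,\VV_\psi)$ has a generic value, and its specialization at $v=1$ is independent of $\psi$.
\end{prop}

\begin{proof}
It is enough to treat a variety $Z$ with a good action of $G=\mu_n$ and a homomorphism $h:H_1([Z/G])\to\Lambda'$, where $\Lambda'$ is a lattice of finite rank. We use induction on $\dim Z$. By additivity we may shrink $Z$, so assume that it is smooth and quasiprojective.

Choose a smooth projective equivariant compactification $\overline Z$ with simple normal crossings boundary. Let $D$ be the union of those boundary components whose meridian has nonzero image under $h$. Put $U=\overline Z\setminus D$, which is $G$-invariant. The map $H_1([Z/G])\to H_1([U/G])$ is surjective, and its kernel is generated by the remaining meridians. So $h$ extends to $[U/G]$. By induction applied to $U\setminus Z$, it suffices to prove the statement for $U$.

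Suppose that $\psi\circ h$ is nonzero on each meridian of $D$. This is a dense open condition on $\psi$. Near each point of $D$ the local system $\VV_\psi$ then has nontrivial monodromy, so its cohomology on a small punctured neighbourhood vanishes. Therefore
\[
H^i_c(U,\VV_\psi)\cong H^i(U,\VV_\psi).
\]
The left side has weights at most $i$. The right side has weights at least $i$, because $U$ is smooth. So these groups are pure, and the Serre polynomial is determined by the dimensions of their eigenspaces.

Choose a finite $G$-CW model of $U$, and take cellular cochains with coefficients in the $\Cp[\Lambda']$-local system defined by $h$. Each $G$-eigenspace is a bounded complex of finitely generated projective $\Cp[\Lambda']$-modules. Its specialization at $\psi$ computes the corresponding eigenspace of $H^*(U,\VV_\psi)$. The ranks of the differentials are constant on a nonempty Zariski open subset of $\Hom(\Lambda',\Cp^\times)$. Such a subset meets the compact torus in a dense open set. This proves the first statement.

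Now let $h$ be unramified. Every meridian is the loop around a puncture of a curve transverse to the boundary, so $D$ is empty and $U=\overline Z$. Being unramified passes to subvarieties, and it is automatic for the proper variety $\overline Z\setminus Z$. So the induction again reduces us to $\overline Z$.

Fix a $G$-invariant K\"ahler metric. For $\psi\in\Hom(\Lambda',\RR)$, let $\theta_\psi$ be the invariant harmonic 1-form representing
\[
\psi\circ h\in H^1([\overline Z/G],\RR)=H^1(\overline Z,\RR)^G .
\]
The local system $\VV_\psi$ is given by the unitary connection $d-2\pi i\theta_\psi$ on the trivial equivariant bundle. Its Hodge numbers are the dimensions of the Dolbeault cohomology groups of $\bar\partial-2\pi i\theta_\psi^{0,1}$.

On each eigenspace and in each bidegree, the associated Laplacians are self-adjoint elliptic operators. They have a fixed principal symbol and depend polynomially on $\psi$. The dimension of the kernel therefore takes its minimum value outside a proper closed real analytic subset of $\Hom(\Lambda',\RR)$. This subset is periodic and nowhere dense, so $\mathsf{E}$ has a generic value.

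Finally, the coefficients of the specialization at $v=1$ are, up to sign, the indices of these Dolbeault complexes on the eigenspaces. An index is constant in a connected family.
\end{proof}

\section{The canonical integration map}\label{proofs}

We return to the category $\CC$ and to $h:H_1(M)\to\Lambda$. Let $\Aa$ be good, and let $q$ be any refinement. Choose a real refinement $q_0$, so that $q-q_0\in\Hom(\Lambda,\QQ/\ZZ)$. For $f\in\Hall(\Aa)$ supported on $\fM_\gamma$, define
\[
\Phi_q(f)=\mathsf{E}\big(f\cdot\nu_{o_{q_0}},\,\VV_{q-q_0}\big)\,x^\gamma ,
\]
and extend additively.

\begin{prop}\label{family}
The map $\Phi_q$ is independent of $q_0$, and it is a ring homomorphism. If $q$ is real, it is the Hodge realization of the Kontsevich--Soibelman map for $o_q$.
\end{prop}

\begin{proof}
Let $q_1$ be another real refinement. By Proposition \ref{exists} and (\ref{change}), we have $\nu_{o_{q_1}}=\nu_{o_{q_0}}\cdot\Upsilon(P)$ with $\VV_P=\VV_{q_1-q_0}$. Since $\VV_{q-q_1}\otimes\VV_{q_1-q_0}\cong\VV_{q-q_0}$, independence follows from Lemma \ref{mult}. The last statement follows on taking $q_0=q$.

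Write $\nu=\nu_{o_{q_0}}$, $\VV=\VV_{q-q_0}$ and $p=(p_1,p_3)$. By (\ref{additive}), $p_2^*\VV\cong p^*(\VV\boxtimes\VV)$. For $f$ and $g$ of classes $\gamma$ and $\delta$ we get
\begin{align*}
\mathsf{E}\big((f\star g)\cdot\nu,\VV\big)
&=\mathsf{E}\big(p^*(f\boxtimes g)\cdot p_2^*\nu,\ p_2^*\VV\big)\\
&=\mathsf{E}\big((f\boxtimes g)\cdot p_!p_2^*\nu,\ \VV\boxtimes\VV\big)\\
&=\mathsf{E}\big(\LL^{\chi(\gamma,\delta)/2}\,(f\cdot\nu)\boxtimes(g\cdot\nu),\ \VV\boxtimes\VV\big)\\
&=(-e_{1/2})^{\chi(\gamma,\delta)}\,\mathsf{E}(f\cdot\nu,\VV)\,\mathsf{E}(g\cdot\nu,\VV).
\end{align*}
The first two equalities use (\ref{push}) and the projection formula. The third is Theorem \ref{ii}, which applies by Proposition \ref{exists}. The fourth is Lemma \ref{mult}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Use a real refinement $q_0$ to identify the refinements with $\Hom(\Lambda,\QQ/\ZZ)$. By Proposition \ref{generic}, for each $f$ the function $q\mapsto\Phi_q(f)|_{u=v=t}$ has a generic value. Define $\Phi^{\can}(f)$ to be this value.

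The function itself is independent of $q_0$ by Proposition \ref{family}. Changing $q_0$ changes the identification by a translation. So $\Phi^{\can}(f)$ is independent of $q_0$ by Lemma \ref{formal}. The same two results show that $\Phi^{\can}$ is a ring homomorphism.

(1) The orientation $o_{q_0}$ and the local systems $\VV_\psi$ are defined on all of $\MM$, and the motivic Behrend function commutes with restriction to open substacks. So $\Phi_q(f)$ does not depend on $\Aa$.

A Calabi--Yau equivalence $\Psi$ induces an isomorphism of shifted symplectic stacks of objects. By (\ref{natural}), after identifying the two groups $\Gamma$, we have
\[
\Phi_q(\Psi f)=\Phi_{q\circ\Psi_*}(f)
\]
for every refinement $q$ of the target category. The map $q\mapsto q\circ\Psi_*$ is an isomorphism of character groups followed by a translation. By Lemma \ref{formal}, $\Phi^{\can}(\Psi f)=\Phi^{\can}(f)$.

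(2) The pullback of $\nu_{o_{q_0}}$ to $Z$ is a $\ZZ[\LL^{-1}]$-linear combination of classes of varieties, so its Serre polynomial is a Laurent polynomial. At $t=1$ we obtain Euler characteristics of these varieties with coefficients in a rank one local system. These do not depend on the local system. So the value is the Euler characteristic of the motivic weight, which is the weighted Euler characteristic in the statement.

(3) We claim that $h$ is unramified. Let $B$ be a smooth curve with smooth compactification $\overline B$, and let $E$ be a family of objects of $\CC$ over $B$. Then $E$ is a bounded coherent complex on $X\times B$, so it extends to a bounded coherent complex on $X\times\overline B$. The extension is perfect because $X\times\overline B$ is smooth. Applying the projection functor onto $\CC$, relative to $\overline B$, gives a family of objects of $\CC$ that extends $E$. The loop around a puncture therefore bounds a disc in $M$, which proves the claim.

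By Proposition \ref{generic}, $q\mapsto\Phi_q(f)$ now has a generic value with coefficients in $R$. The arguments above apply to it unchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{even}]
If the form is even, then $q=0$ is a real refinement. By Proposition \ref{exists}, $o_0$ is orientation data. By (\ref{natural}), every Calabi--Yau equivalence preserves it, and hence preserves the map (\ref{ksmap}).
\end{proof}

\begin{rem}
If $\Lambda=0$, then $\Phi^{\can}$ is the Serre polynomial of the Kontsevich--Soibelman map for $o_0$. In case (3) of Theorem \ref{main}, Proposition \ref{generic} shows that at $v=1$ the canonical map agrees with the Kontsevich--Soibelman map for every $o_q$. So passing to the generic value does not change the Hodge spectrum.
\end{rem}

We can now use symmetry and wall crossing together. Let $\tau$ be a stability condition whose semistable objects of each phase form a good subcategory, with stacks $\fM^\tau_\gamma$ of finite type. Set
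\[
A^\tau_\gamma=\Phi^{\can}([\fM^\tau_\gamma]).
\]

\begin{cor}
For every Calabi--Yau equivalence $\Psi$, the elements $A^{\Psi\tau}_{\Psi\gamma}$ and $A^\tau_\gamma$ have the same coefficient. Let $\tau'$ be another stability condition as above. Suppose that the $\tau'$-Harder--Narasimhan factors of objects of $\fM^\tau_\gamma$ are $\tau$-semistable of the same $\tau$-phase, and that only finitely many types $(\gamma_1,\ldots,\gamma_k)$ occur. Suppose also that the stratum of each type consists of all iterated extensions of $\tau'$-semistable objects of these classes. Then
\[
A^\tau_\gamma=\sum_{(\gamma_1,\ldots,\gamma_k)}A^{\tau'}_{\gamma_1}\cdots A^{\tau'}_{\gamma_k}.
\]
\end{cor}

\begin{proof}
The first statement is Theorem \ref{main}(1). For the second, apply $\Phi^{\can}$ to the Harder--Narasimhan identity in the Hall algebra of $\tau$-semistable objects of the given phase.
\end{proof}

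\section{Examples}\label{examples}

\begin{examp}[Quivers with potential]
Let $\CC$ come from the uncompleted Ginzburg dg algebra of a finite quiver with a polynomial potential. The standard bimodule resolution builds $\RHom(E,F)$ from shifts of the complexes $\Hom(E_i,F_j)$, where $i$ and $j$ are vertices. The determinant of such a complex is
\[
\det(E_i)^{-\operatorname{rk}F_j}\boxtimes\det(F_j)^{\operatorname{rk}E_i}.
\]
So $L$ is an external product on each component of $\MM\times\MM$, and $\Lambda=0$. Theorem \ref{even} gives a motivic integration map that is preserved by every Calabi--Yau equivalence between such categories, whether or not it is a composite of mutations.
\end{examp}

\begin{examp}[The very general quintic]
Let $\CC=\Perf(X)$ for a smooth projective Calabi--Yau threefold $X$. The Chern character of the universal complex gives maps
\[
H_1(M)\to H^{2k-1}(X,\QQ)(k).
\]
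By Grothendieck--Riemann--Roch, the pairing $\langle\,,\rangle$ factors through their sum. Any loop in $M$ comes from a finite diagram of schemes of finite type. The first homology of such a diagram has a mixed Hodge structure with Hodge types in $\{-1,0\}^2$, and the maps above are morphisms of mixed Hodge structures on it. Their images are therefore Hodge substructures of type $\{(-1,0),(0,-1)\}$.

For a very general quintic, $H^1$ and $H^5$ vanish, and $H^3$ is an irreducible rational Hodge structure with $h^{3,0}\neq0$. So there are no such substructures and $\Lambda=0$. Theorem \ref{even} gives motivic Donaldson--Thomas invariants that are invariant under all Calabi--Yau autoequivalences.
\end{examp}

\begin{examp}[A case in which the generic value is used]
Let $X=C\times S$, with $C$ an elliptic curve and $S$ a projective K3 surface. Take $E$ in the family of line bundles pulled back from $\Pic^0(C)$, and $F$ in the family of skyscraper sheaves. Then $L(E,F)$ is the dual of the Poincar\'e bundle. So $H_1(X)=H_1(C)$ pairs unimodularly with $H_1(\Pic^0(C))$, and $H_1(X)/2$ injects into $\Lambda/2\Lambda$. Between two skyscraper sheaves $L$ is trivial, since the complex $\RHom(E,F)$ is supported in codimension three. The form therefore has rank at least four modulo $2$, and we are in the situation of Remark \ref{noq}.

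As $q$ runs through the real refinements, the restriction of $o_q$ to the stack $X\times B\mathbb{G}_m$ of skyscraper sheaves runs through all four square roots. For one of them, the Kontsevich--Soibelman invariant of this stack has nonzero Serre polynomial. For the other three it has Serre polynomial zero, since a nontrivial rank one local system on $C$ has no cohomology. So the Kontsevich--Soibelman invariants of a single category do depend on the orientation data. The canonical invariant of this stack is zero.
\end{examp}

\begin{thebibliography}{BBBJ}

\bibitem[AHR]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, arXiv:1912.06162.

\bibitem[Beh]{Beh} K.~Behrend, \emph{Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. \textbf{170} (2009).

\bibitem[BBBJ]{BBBJ} O.~Ben-Bassat, C.~Brav, V.~Bussi and D.~Joyce, \emph{A `Darboux theorem' for shifted symplectic structures on derived Artin stacks, with applications}, Geom. Topol. \textbf{19} (2015).

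\bibitem[Bl]{Bl} A.~Blanc, \emph{Topological K-theory of complex noncommutative spaces}, Compos. Math. \textbf{152} (2016).

\bibitem[BD]{BD} C.~Brav and T.~Dyckerhoff, \emph{Relative Calabi--Yau structures II: shifted Lagrangians in the moduli of objects}, Selecta Math. \textbf{27} (2021).

\bibitem[Bu]{Bu} C.~Bu, \emph{A motivic integral identity for $(-1)$-shifted symplectic stacks}, arXiv:2405.10092.

\bibitem[BJM]{BJM} V.~Bussi, D.~Joyce and S.~Meinhardt, \emph{On motivic vanishing cycles of critical loci}, J. Algebraic Geom. \textbf{28} (2019).

\bibitem[Dav]{Dav} B.~Davison, \emph{Orientation data in motivic Donaldson--Thomas theory}, D.Phil. thesis, Oxford, 2011, arXiv:1006.5475.

\bibitem[DL]{DL} J.~Denef and F.~Loeser, \emph{Motivic exponential integrals and a motivic Thom--Sebastiani theorem}, Duke Math. J. \textbf{99} (1999).

\bibitem[GL]{GL} M.~Green and R.~Lazarsfeld, \emph{Deformation theory, generic vanishing theorems, and some conjectures of Enriques, Catanese and Beauville}, Invent. Math. \textbf{90} (1987).

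\bibitem[Joh]{Joh} D.~Johnson, \emph{Spin structures and quadratic forms on surfaces}, J. London Math. Soc. \textbf{22} (1980).

\bibitem[JU]{JU} D.~Joyce and M.~Upmeier, \emph{Orientation data for moduli spaces of coherent sheaves over Calabi--Yau 3-folds}, Adv. Math. \textbf{381} (2021), arXiv:2001.00113.

\bibitem[KPS]{KPS} T.~Kinjo, H.~Park and P.~Safronov, \emph{Cohomological Hall algebras for 3-Calabi--Yau categories}, arXiv:2406.12838.

\bibitem[KS]{KS} M.~Kontsevich and Y.~Soibelman, \emph{Stability structures, motivic Donaldson--Thomas invariants and cluster transformations}, arXiv:0811.2435.

\bibitem[KW]{KW} T.~Kr\"amer and R.~Weissauer, \emph{Vanishing theorems for constructible sheaves on abelian varieties}, J. Algebraic Geom. \textbf{24} (2015).

\bibitem[L\^e]{Le} Q.~T.~L\^e, \emph{Proofs of the integral identity conjecture over algebraically closed fields}, Duke Math. J. \textbf{164} (2015).

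\bibitem[NO]{NO} N.~Nekrasov and A.~Okounkov, \emph{Membranes and sheaves}, Algebr. Geom. \textbf{3} (2016).

\bibitem[TV]{TV} B.~To\"en and M.~Vaqui\'e, \emph{Moduli of objects in dg-categories}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{40} (2007).

\end{thebibliography}
\end{document}
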